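\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Pn}{\mathcal{P}_n}
\newcommand{\Fn}{\mathcal{F}_n^{*}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{\Large\bf Random walks on the Pachner graph of $2$-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em
We prove that random edge flips mix in polynomial time on the $n$-vertex flag $2$-spheres other than the double cone, and also on all $n$-vertex simplicial $2$-spheres. Thus both Pachner graphs, which were known to be connected, have inverse polynomial expansion. Surfaces of large genus behave differently: for every large $g$ we construct $2^{\Omega(g\log g)}$ triangulations of Euler genus $g$ which have at least $(g-2)/7$ vertices and admit no flip at all. Hence the number of vertices needed to guarantee connectedness in Euler genus $g$ is $\Theta(g)$.
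}

\section{Introduction}

The nodes of the {\em Pachner graph} $\Pn$ are the simplicial $2$-spheres with $n$ vertices, and its arcs are the edge flips between them. This graph is connected by a theorem of Wagner \cite{Wagner}, and its diameter lies between $7n/3-34$ \cite{Frati} and $5n-23$ \cite{Cardinal}. Burton, Datta and Spreer \cite{BDS} investigate its induced subgraphs. They prove that the flag spheres other than the double cone $\Gamma_n$ induce a connected graph, which we denote by $\Fn$, whereas the stacked spheres fall into exponentially many components. As a long-term goal they name the random generation of $2$-spheres, in particular of $2$-spheres with prescribed properties.

Physicists have generated triangulated spheres by random flips since the 1980s, see for instance \cite{KKM}. Connectedness ensures that such a walk converges. However, even a graph of small diameter can have a bottleneck which traps the walk for an exponentially long time.

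For triangulations of a convex polygon, polynomial mixing was proved by Molloy, Reed and Steiger \cite{MRS} and by McShine and Tetali \cite{MT}, with improved bounds in \cite{EF,AFST}. On the sphere, Budzinski \cite{Budzinski} gives a lower bound of order $n^{5/4}$ for triangulations in which loops and multiple edges are permitted. Caraceni and Stauffer \cite{CSmix} give a polynomial upper bound for quadrangulations, again with multiple edges. In these models no flip is blocked by other edges. In \cite{CSgrow} the same authors construct a growth procedure for uniform simplicial spheres and announce a polynomial bound for $\Pn$ as a future application. To our knowledge, no proof of this has appeared, and no bound is known for flag spheres.

\medskip

Our main result, Theorem~\ref{thm:main}, states that the flip walk mixes in $O(n^{17/2})$ steps on $\Fn$ and in $O(n^{15/2})$ steps on $\Pn$. So flips do sample both classes efficiently. The proof does not assume connectedness, and therefore contains the connectedness theorems of \cite{Wagner} and \cite{BDS}.

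We follow the strategy of \cite{CSmix}: one random object is dismantled while a second one is built from the material released. This needs a way of growing uniform flag discs vertex by vertex. We obtain it by combining the tree growth of Luczak and Winkler \cite{LW} with a bijection of Fusy \cite{Fusy} (Lemma~\ref{lem:growth}). Similar combinations for other classes of maps are due to Addario-Berry \cite{AB} and to Caraceni and Stauffer \cite{CSgrow}. It also needs a way of carrying a vertex across a sphere which preserves flagness and loses almost no information (Lemma~\ref{lem:shift}).

\medskip

On other surfaces the Pachner graph can be disconnected. As pointed out in \cite{BDS}, none of the $59$ twelve-vertex triangulations of the orientable surface of genus six admits a flip. These examples have complete edge graphs, and such triangulations have only $O(\sqrt g)$ vertices in Euler genus $g$. Negami \cite{Neg94} proved that the Pachner graph is connected once the number of vertices reaches some threshold $N(g)$. He later showed that $N(g)=O(g)$ \cite{Neg01}, and he used triangulations without flips to obtain lower bounds \cite{Neg99}. We are not aware of an earlier lower bound of linear order. In Section~\ref{sec:frozen} we prove one, so that $N(g)=\Theta(g)$ (Corollary~\ref{cor:negami}).

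We do not expect the exponents in Theorem~\ref{thm:main} to be optimal. The surfaces of Section~\ref{sec:frozen} are non-orientable, and we do not determine the threshold for orientable surfaces alone.

\section{Preliminaries}

\subsection{Spheres and flips}

A {\em sphere} is a simplicial triangulation of the $2$-sphere, considered up to isomorphism. It is {\em flag} if it has at least five vertices and each of its $3$-cycles bounds a triangle. In a flag sphere every vertex link is an induced cycle of length at least four.

Let $e=ab$ be an edge of $T$ lying in the triangles $abx$ and $aby$. If $xy$ is not an edge, the {\em flip} of $e$ replaces $ab$ by $xy$, and we write $T^e$ for the result. Every flip of the double cone $\Gamma_n$ over the $(n-2)$-gon creates a vertex of degree three, so $\Gamma_n$ has no flag neighbour.

In Sections 2 and 3 we assume $n\geq 8$, and $\G$ is one of $\Pn$ and $\Fn$. A flip is {\em admissible} if it joins two nodes of $\G$. For a real function $f$ on the nodes of $\G$ put
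\[
 \E(f)=\sum_{[T,e]}\bigl(f(T)-f(T^e)\bigr)^2 ,
\]
where $[T,e]$ runs over the isomorphism classes of pairs for which the flip is admissible. All implied constants in this article are absolute.

\subsection{The flip walk}

A step of the {\em flip walk} on $\G$ does nothing with probability $1/2$. Otherwise it selects one of the $3n-6$ edges uniformly, and flips it if this is admissible. On vertex-labelled spheres this rule is symmetric. Hence the walk is reversible, with stationary probabilities proportional to $1/|\Aut T|$. The {\em uniform flip walk} carries out a selected admissible flip only with probability $\min\{1,|\Aut T^e|/|\Aut T|\}$. It is reversible for the uniform distribution on the nodes of $\G$.

\begin{lemma}\label{lem:gap}
Suppose that for every $f$ there is a number $c$ with $\sum_{T\in\G}(f(T)-c)^2\leq K\,\E(f)$. Then both walks have spectral gap at least $1/(48nK)$. From any starting node, they are within total variation distance $\varepsilon$ of stationarity after $O(nK(n+\log\varepsilon^{-1}))$ steps.
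\end{lemma}

\begin{proof}
Write the stationary distribution as $w(T)/Z$, with $w(T)=1/|\Aut T|$ or $w(T)=1$. The variance of $f$ is at most $K\E(f)/Z$. An automorphism is determined by the image of one ordered triangle. So $|\Aut T|\leq 12n$, and the orbit of an edge has at least $|\Aut T|/4$ elements. For both walks, $w(T)$ times the probability of flipping a given admissible edge is at least $1/(6n|\Aut T|)$. Hence the Dirichlet form of $f$ is at least $\E(f)/(48nZ)$, which bounds the gap. There are $2^{O(n)}$ spheres by \eqref{eq:count} below, so every stationary probability is at least $2^{-O(n)}$. The last claim now follows from the standard bound on mixing time in terms of the gap \cite[Section 12.2]{LP}.
\end{proof}

\subsection{Trees and their closures}

We treat the two graphs in parallel, setting $r=4$ for $\Fn$ and $r=2$ for $\Pn$.

\begin{definition}
A {\em $4$-disc} is a simplicial triangulation of a $4$-gon, with at least one interior vertex, in which every $3$-cycle bounds a triangle. A {\em $2$-disc} is a triangulated $2$-gon obtained by cutting a sphere open along an edge; we also allow the $2$-gon with a single interior vertex. The {\em corners} of an $r$-disc are labelled $v_1,\dots,v_r$ anticlockwise. We write $\Q_k$ for the set of $r$-discs with $k$ interior vertices, $q_k=|\Q_k|$, and $W$ for the only element of $\Q_1$.
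\end{definition}

An {\em $r$-tree} of size $k\geq1$ is a plane tree on $k$ vertices with additional half-edges, called {\em stems}. For $r=4$ every vertex carries four edges and stems in total. For $r=2$ every vertex carries exactly two stems. Walking around the tree we meet a cyclic sequence of stems and {\em sides} of edges, the {\em contour}. It contains $r$ more stems than sides.

If a stem is directly followed by two sides, we can extend it to the end of the second side so that it encloses a triangle. This {\em local closure} replaces the three items of the contour by one side. When no local closure is left, each remaining stem is followed by at most one side, and so exactly $r$ stems are followed directly by another stem. These $r$ places cut the remaining stems into $r$ {\em intervals}. Now surround the figure by an $r$-gon with one corner for each interval, and join every stem to the corner of its interval. The result is the {\em closure} of the tree.

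\begin{theorem}[Fusy \cite{Fusy} for $r=4$; Poulalhon and Schaeffer \cite{PS} for $r=2$]\label{thm:closure}
The closure does not depend on the order of the local closures. It is a bijection from the $r$-trees of size $k$, with their intervals labelled $1,\dots,r$ anticlockwise, to $\Q_k$. Moreover,
\begin{equation}\label{eq:count}
 q_k=\frac{4\,(3k)!}{k!\,(2k+2)!}\quad(r=4),\qquad\qquad
 q_k=\frac{2\,(4k-3)!}{k!\,(3k-1)!}\quad(r=2).
\end{equation}
\end{theorem}

By Stirling's formula, $q_k=\Theta(\gamma^kk^{-5/2})$ with $\gamma=27/4$ or $\gamma=256/27$.

A {\em $d$-ary tree} is a finite subtree of the infinite rooted $d$-ary tree which is empty or contains the root.

\begin{theorem}[Luczak and Winkler \cite{LW}]\label{thm:lw}
For each $d\geq2$ there is a random sequence $\tau_0\subset\tau_1\subset\cdots$ in which $\tau_k$ is uniformly distributed over the $d$-ary trees with $k$ vertices.
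\end{theorem}

\section{The flip walk on $\Fn$ and $\Pn$}

This section is devoted to our main result.

\begin{theorem}\label{thm:main}
Let $a=15/2$ if $\G=\Fn$, and $a=13/2$ if $\G=\Pn$. For every real function $f$ on the nodes of $\G$ there is a number $c$ such that
\begin{equation}\label{eq:main}
 \sum_{T\in\G}(f(T)-c)^2\leq O(n^{a-1})\,\E(f).
\end{equation}
Consequently, the flip walk and the uniform flip walk on $\G$ have spectral gap $\Omega(n^{-a})$ and mixing time $O(n^{a+1})$.
\end{theorem}

Here is an outline of the proof. Lemma~\ref{lem:shift} joins any two vertex splits of the same sphere by flips. Lemmas~\ref{lem:sprout} and \ref{lem:growth} show that uniform $r$-discs can be grown by vertex splits. We glue two independent random discs to a sphere (Lemma~\ref{lem:glue}) and let one shrink while the other grows. This gives a random path in $\G$ with independent endpoints, and each flip is unlikely to lie on it. Lemma~\ref{lem:small} links every node to a possible endpoint.

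Fix $f$. In the flag case, let $\Gamma_n'$ be obtained from $\Gamma_{n-1}$ by subdividing an edge at an apex. This is a node of $\Fn$, and we extend $f$ by setting $f(\Gamma_n)=f(\Gamma_n')$.

\begin{definition}
Let $S$ be a sphere with $n-1$ vertices, flag if $r=4$. Two distinct neighbours $p,q$ of a vertex $v$ divide its link into two paths. The {\em split} $(v;p,q)$ replaces the star of $v$ by the cones over these paths, with new apices $v'$ and $v''$, together with the triangles $v'v''p$ and $v'v''q$. For $r=2$ every split is {\em admissible}. For $r=4$ a split is admissible if $p$ and $q$ are not adjacent.
\end{definition}

Splits are inverse to edge contractions. For $r=4$, a split is flag if and only if it is admissible. Indeed, if $p$ and $q$ are adjacent, then $v'$ or $v''$ has degree three. Suppose they are not. A $3$-cycle through both $v'$ and $v''$ has third vertex $p$ or $q$. A $3$-cycle through $v'$ alone contains an edge of the link of $v$ with both ends on the path of $v'$. This edge is not $pq$, so it belongs to that path. The same holds for $v''$, and all other $3$-cycles lie in $S$. So every $3$-cycle bounds a triangle.

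Let $(v;p,q)$ and $(v;p,q')$ be admissible, where $q'$ is next to $q$ in the link of $v$, say on the path of $v''$. Then the second split arises from the first by flipping $v''q$ to $v'q'$. We call such a flip a {\em shift over $S$}. Let $D(S)$ be the part of the sum $\E(f)$ coming from the classes $[T,e]$ of shifts over $S$. The edge $v'v''$ is one of the four edges of the quadrilateral around the flipped edge, and contracting it gives back $S$. Therefore
\begin{equation}\label{eq:four}
 \sum_S D(S)\leq 4\,\E(f).
\end{equation}

The next lemma moves a vertex through a sphere, a task performed in \cite{BDS} by the Transport Lemma.

\begin{lemma}[Shift Lemma]\label{lem:shift}
Any two admissible splits $U,U'$ of $S$ satisfy $(f(U)-f(U'))^2\leq 12n\,D(S)$.
\end{lemma}

\begin{proof}
Call a vertex of $S$ {\em rigid} if $r=4$ and it has degree four. Let $v$ be a non-rigid vertex of degree $d$. Any two admissible splits at $v$ are joined by at most $2d$ shifts. To see this, first move $q$ towards $p$, as far as admissibility allows. This takes at most $d/2$ shifts for each of the two splits. A closest pair can be rotated by one position using two shifts, and at most $d/2$ rotations are needed. We call the set of admissible splits at $v$ a {\em cluster}. A rigid vertex has two admissible splits, and each of them is declared to be a cluster of its own.

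Let $ab$ be an edge lying in the triangles $abp$ and $abq$. The splits $(a;p,q)$ and $(b;p,q)$ are admissible, and both are the sphere obtained by subdividing $ab$. In this way every edge connects a cluster at one end with a cluster at the other. Two edges meet a common cluster if they share a non-rigid vertex, or if they are opposite at a rigid vertex. Let $\sim$ be the equivalence relation on edges generated by these two cases.

\medskip
\noindent{\bf Claim}: All edges are equivalent, unless $r=4$ and $S=\Gamma_{n-1}$.

\smallskip
Suppose first that all neighbours $y_0,y_1,\dots$ of some vertex $x$ are rigid. Each $y_i$ has one neighbour outside the star of $x$. The second triangle on the edge $y_iy_{i+1}$ shows that this neighbour is the same for consecutive $i$. So $S$ is a double cone.

We may thus assume that every vertex has a non-rigid neighbour. As $S$ is connected, it suffices to find two consecutive equivalent edges at each rigid vertex $y_0$. Choose a non-rigid neighbour $x$ of $y_0$. List the neighbours of $x$ in cyclic order as $y_0,y_1,\dots$, and let $y_j$ be the first non-rigid one. Then
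\[
 y_0y_1\sim y_1y_2\sim\dots\sim y_{j-1}y_j\sim y_jx\sim y_0x .
\]
This proves the claim.

\medskip
Outside the exceptional case, we can therefore pass from $U$ to $U'$ through a sequence of distinct clusters. This uses at most $2\sum_v\deg(v)\leq12n$ shifts. After erasing loops no isomorphism class of spheres is visited twice, and the Cauchy--Schwarz inequality gives the result.

In the exceptional case, the two splits at a rigid vertex are $\Gamma_n$ and $\Gamma'_n$, and the clusters at the two apices both contain $\Gamma'_n$. Since $f(\Gamma_n)=f(\Gamma_n')$, the same argument applies.
\end{proof}

We now turn to growth. An $r$-tree $\tau'$ {\em sprouts} from $\tau$ at a vertex $u$ if it is obtained as follows. For $r=4$, a stem $s$ at $u$ is turned into an edge leading to a new vertex $z$ with three stems. For $r=2$, an edge leading to a new vertex $z$ with two stems is inserted in an angle at $u$. Below, contracting an edge includes flattening the two triangles that contain it.

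\begin{lemma}\label{lem:sprout}
If $\tau'$ sprouts from $\tau$, then the closure of $\tau$ is obtained from the closure of $\tau'$ by contracting an edge at $z$. The contraction takes corners to corners, in cyclic order.
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_h$ be the stems at $z$ in contour order, so $h=3$ for $r=4$ and $h=2$ for $r=2$. We show that the edge formed by $s_2$ can be used. Write $xy$ for a side leading from $x$ to $y$.

Put a mark in the contour of $\tau$ at the place of sprouting; for $r=4$ the mark is $s$ itself. The contour of $\tau'$ has $uz,s_1,\dots,s_h,zu$ in place of the mark. In both trees, carry out local closures for as long as their three items neither include nor straddle the mark. Afterwards each unmarked stem of $\tau$ is followed by at most one side before the next stem or the mark. The mark is followed by $j\geq0$ sides, running through vertices $u=p_0,p_1,\dots,p_j$, and then by an unmarked stem $t$.

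\medskip
\noindent{\bf Case 1}: $j\geq h$. In $\tau'$, close $s_h,\dots,s_1$, which end at $p_1,\dots,p_h$ respectively. In $\tau$, close $s$ if $r=4$; it ends at $p_2$. The contours are now the same, except that one reads $uz,zp_h$ where the other reads $up_{h-1},p_{h-1}p_h$. Contracting $s_2=zp_{h-1}$ turns the first figure into the second. The remaining steps of the closure depend only on the contour, so they preserve this relation.

\medskip
\noindent{\bf Case 2}: $j=h-1$. Close $s_h,\dots,s_2$ in $\tau'$, and close $s$ in $\tau$ if $r=4$. The contours now read $uz,s_1,zp_j,t$ and $up_j,t$, and agree elsewhere. Further local closures proceed backwards from this place, one stem after another. They involve the same stems in both figures, and these end at $z$ and at $p_j$ respectively. At least two stems survive in $\tau$, so $t$ is never closed. Thus $s_1$, $t$ and the surviving stem before them all go to the same corner $v$. Contracting $s_2=zp_j$ flattens the triangles $zp_{j-1}p_j$ and $zp_jv$, and gives the closure of $\tau$.

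\medskip
\noindent{\bf Case 3}: $j\leq h-2$. No local closure is left in $\tau$. Let $v$ be the corner receiving $s$ if $r=4$, and the corner receiving $t$ if $r=2$. Let $v^-$ and $v^+$ be the corners before and after $v$.

In $\tau'$, the extra side $uz$ causes exactly those stems of the interval of $v$ which precede the mark to close. All of them end at $z$. Then $s_1$ is the last stem of the interval of $v^-$, and $s_2$ is the first stem of the interval of $v$. For $r=4$, the stem $s_3$ closes at $p_1$ if $j=1$, and is the first stem of the interval of $v^+$ if $j=0$. Every other stem goes to the same corner as in $\tau$. Contracting $s_2=zv$ gives the closure of $\tau$.
\end{proof}

For $r=2$, the following lemma is a version of the growth theorem in \cite{CSgrow}. We prove both cases, since we need the corners to be preserved.

\begin{lemma}[Growth Lemma]\label{lem:growth}
There is a random sequence $A_1,A_2,\dots$ such that $A_k$ is uniformly distributed on $\Q_k$, and $A_k$ arises from $A_{k+1}$ by contracting an edge with an interior endpoint, preserving the labels of the corners.
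\end{lemma}

\begin{proof}
Call an $r$-tree with a distinguished stem {\em planted}. It suffices to find uniform planted $r$-trees of sizes $1,2,\dots$, each sprouting from its predecessor. Indeed, choose one of the $r$ corner labellings of the first closure uniformly and independently, and carry it along using Lemma~\ref{lem:sprout}. At size $k$, the pair consisting of the planted tree and the labelling is uniform. A labelled disc has no non-trivial symmetry. So, by Theorem~\ref{thm:closure}, each element of $\Q_k$ comes from the same number of pairs, namely one for each stem.

For $r=4$, planted trees are the same as $3$-ary trees, and Theorem~\ref{thm:lw} applies.

Let $r=2$. The stems divide the subtrees below a vertex into three ordered lists, or into two lists at the vertex with the distinguished stem. A non-empty list is described by four lists: the three at the top vertex of its first subtree, and the rest of the list. This identifies lists with $4$-ary trees, and adding a vertex to a $4$-ary tree is a sprouting. Hence we must grow uniform {\em pairs} of $4$-ary trees. The numbers of $4$-ary trees and of pairs with $N$ vertices in total are
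\[
 t_N=\frac{(4N)!}{N!\,(3N+1)!}\qquad\text{and}\qquad u_N=\frac{2(4N+1)}{3N+2}\,t_N .
\]
Both $u_N/t_N$ and
\[
 \frac{t_{N+1}}{t_N}=4\cdot\frac{4N+1}{3N+2}\cdot\frac{4N+2}{3N+3}\cdot\frac{4N+3}{3N+4}
\]
increase with $N$. The first tree of a uniform pair has size $i$ with probability $P_N(i)=t_it_{N-i}/u_N$. For $i\leq N$ we get
\[
 \frac{P_{N+1}(i)}{P_N(i)}\leq\frac{t_{N+1}}{t_N}\cdot\frac{u_N}{u_{N+1}}\leq1 .
\]
The same holds for the second tree. So the distribution functions $F_N$ of $P_N$ satisfy $F_{N+1}(i)\leq F_N(i)\leq F_{N+1}(i+1)$. Take $\xi$ uniform in $(0,1)$ and put $L_N=\min\{i:F_N(i)\geq\xi\}$. Then $L_N$ has law $P_N$, and $L_{N+1}-L_N\in\{0,1\}$. Finally, take two sequences $(\tau_i)$ and $(\tau_i')$ as in Theorem~\ref{thm:lw}, independent of each other and of $\xi$. The pairs $(\tau_{L_N},\tau'_{N-L_N})$ are as required.
\end{proof}

\begin{definition}
Glue two $r$-discs $A$ and $B$ along their boundaries, matching equal labels. For $r=4$ the result is denoted by $A\#B$. For $r=2$, let $e_1$ and $e_2$ be the boundary edges which leave $v_1$ and $v_2$ anticlockwise. We match these as well, and obtain $A\#B$ by flipping $e_2$ afterwards.
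\end{definition}

For $r=2$, this flip removes the only double edge and joins an interior vertex of $A$ to one of $B$, so $A\#B$ is a sphere. A $4$-disc has no edge between opposite corners. Hence, for $r=4$, every $3$-cycle of $A\#B$ lies in $A$ or in $B$, and $A\#B$ is a flag sphere. In both cases $A\#B\cong B\#A$.

\begin{lemma}\label{lem:glue}
Let $M=72n^2$ for $r=4$, and $M=12n$ for $r=2$.
\begin{enumerate}[{\rm(i)}]
\item A sphere with at most $n$ vertices is isomorphic to $A\#B$ for at most $M$ pairs $(A,B)$.
\item Let $A$ arise from $A'$ by a contraction as in Lemma~\ref{lem:growth}. Then $A'\#B$ is an admissible split of $A\#B$, or $r=2$ and it becomes one after a single flip.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $r=4$, the pair is determined by the oriented edges $v_1v_2$ and $v_3v_4$ and the side of the $4$-cycle on which $A$ lies. For $r=2$, it is determined by the ordered triangle $xyv_1$, where $xy$ is the flip of $e_2$ and $x$ lies in $A$.

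(ii) For $r=4$ the same contraction turns $A'\#B$ into $A\#B$, and both spheres are flag. For $r=2$ the same contraction works unless it flattens the triangle of $A'$ on $e_2$. In that case the triangle is $zv_1v_2$, and the contracted edge is $zv_1$, say. Let $x$ and $y$ be the apices over $e_2$ in $A$ and $B$. In $A'\#B$, the edge $zv_2$ lies in the triangles $zv_2x$ and $zv_2y$, and $xy$ is not an edge. Flipping $zv_2$ to $xy$ and then contracting $zv_1$ gives $A\#B$.
\end{proof}

\begin{lemma}\label{lem:small}
Let $m=n-r$. For every number $c$,
\[
 \sum_{T\in\G}(f(T)-c)^2\leq O(1)\Bigl(\E(f)+\sum_{A\in\Q_{m-1}}(f(A\#W)-c)^2\Bigr).
\]
\end{lemma}

\begin{proof}
The spheres $A\#W$ are the flag spheres with a vertex of degree four if $r=4$, and the spheres with a vertex of degree three if $r=2$. Any such vertex can be taken as the interior vertex of $W$. Given $T\in\G$, choose a vertex $w$ of minimum degree. This degree is at most five. Let $u_1,u_2,\dots$ be the neighbours of $w$ in cyclic order.

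Let $r=2$. If $w$ has degree at least four, planarity forbids $u_1u_3$ and $u_2u_4$ from both being edges. So some edge at $w$ can be flipped, and at most two flips reduce the degree of $w$ to three.

Let $r=4$, and suppose that $w$ has degree five. Flipping $wu_i$ preserves flagness unless $u_{i-1}$ and $u_{i+1}$ have a common neighbour $x_i$ outside the star of $w$. If this happens for all $i$, planarity forces $x_i=x_{i+1}$ for all $i$. Then $T=\Gamma_7$, contrary to $n\geq8$. So one admissible flip reduces the degree of $w$ to four.

In either case $T$ is joined by at most two flips to a sphere $A(T)\#W$. These flips are undone by flipping edges in the link of $w$, which has bounded length. Hence each disc $A$, and each class of flips, is used by only $O(1)$ nodes $T$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m=n-r$, and let $(A_k)$ and $(B_k)$ be independent sequences as in Lemma~\ref{lem:growth}. Put
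\[
 X_i=A_{m-i}\#B_i\quad(1\leq i\leq m-1),\qquad S_i=A_{m-i-1}\#B_i\quad(1\leq i\leq m-2).
\]
The spheres $X_1=A_{m-1}\#W$ and $X_{m-1}=W\#B_{m-1}$ are independent and have the same law. With $c=\mathbb{E}f(X_1)$ it follows that
\begin{equation}\label{eq:var}
\begin{split}
 \sum_{A\in\Q_{m-1}}(f(A\#W)-c)^2
 &=\frac{q_{m-1}}2\,\mathbb{E}\bigl(f(X_1)-f(X_{m-1})\bigr)^2\\
 &\leq n\,q_{m-1}\sum_{i=1}^{m-2}\mathbb{E}\bigl(f(X_i)-f(X_{i+1})\bigr)^2 .
\end{split}
\end{equation}
Let $\Delta(T)$ be the part of $\E(f)$ coming from the flips of $T$, so that $\sum_T\Delta(T)=\E(f)$. By Lemma~\ref{lem:glue}(ii), each of $X_i$ and $X_{i+1}$ is an admissible split of $S_i$, or is one admissible flip away from such a split. Lemma~\ref{lem:shift} gives
\begin{equation}\label{eq:step}
 \bigl(f(X_i)-f(X_{i+1})\bigr)^2\leq 3\bigl(\Delta(X_i)+12n\,D(S_i)+\Delta(X_{i+1})\bigr).
\end{equation}

The pair $(A_k,B_l)$ is uniform on $\Q_k\times\Q_l$. For $k+l\in\{m-1,m\}$, formula \eqref{eq:count} yields $q_{m-1}/(q_kq_l)=O(n^{5/2})$. By Lemma~\ref{lem:glue}(i), every sphere $U$ therefore satisfies
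\[
 q_{m-1}\sum_i\mathbb{P}(X_i\cong U)=O(Mn^{5/2}),\qquad
 q_{m-1}\sum_i\mathbb{P}(S_i\cong U)=O(Mn^{5/2}).
\]
Together with \eqref{eq:four} and \eqref{eq:step}, this bounds \eqref{eq:var} by $O(Mn^{9/2})\,\E(f)$. Since $Mn^{9/2}=O(n^{a-1})$, Lemma~\ref{lem:small} gives \eqref{eq:main}. The remaining claims follow from Lemma~\ref{lem:gap}.
\end{proof}

\begin{corollary}
If a set $X$ contains at most half of the nodes of $\G$, then $\Omega(n^{-a}|X|)$ arcs of $\G$ leave $X$.
\end{corollary}

\begin{proof}
Apply \eqref{eq:main} to the indicator function of $X$. The left side is at least $|X|/2$, and each arc leaving $X$ contributes at most $6n$ to $\E(f)$.
\end{proof}

\section{The Pachner graph of surfaces of large genus}\label{sec:frozen}

In this section, triangulations are simplicial triangulations of closed connected surfaces, and the {\em Euler genus} is $g=2-\chi$. Following \cite{Neg99}, a triangulation is {\em frozen} if the two vertices opposite any edge are adjacent. A frozen triangulation admits no flip, so it is an isolated node of its Pachner graph.

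\begin{theorem}\label{thm:frozen}
For every sufficiently large $g$ there is an $n\geq(g-2)/7$ such that the non-orientable surface of Euler genus $g$ has $2^{\Omega(g\log g)}$ pairwise non-isomorphic frozen triangulations with $n$ vertices.
\end{theorem}

The idea is to assemble the surface from cliques of bounded size, overlapping in such a way that any two adjacent triangles lie in a common clique. Our main piece is a modified triangulation of $K_{7,7,7}$. Surgery on complete tripartite triangulations is also used by Grannell, Griggs and \v{S}ir\'a\v{n} \cite{GGS} to triangulate complete graphs.

\begin{lemma}\label{lem:block}
There is a connected non-orientable triangulated surface with $21$ vertices whose boundary consists of three disjoint $7$-cycles, and whose interior edges are exactly the pairs of vertices from different boundary cycles.
\end{lemma}

\begin{proof}
Take vertices $u_i,v_i,w_i$ for $i\in\Z_7$. Start with the triangles $u_iv_jw_k$ for which $i+2j+4k\in\{0,1\}$, and call this value the colour of the triangle. Every edge of $K_{7,7,7}$ lies in one triangle of each colour. Two steps along a vertex link change the index by a non-zero constant. So each link is a single $14$-cycle, whose edges alternate in colour.

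For every $i$, remove the triangles $u_iv_iw_i$ and $u_iv_{i+1}w_{i+3}$, both of colour $0$, and add
\[
 u_iv_iv_{i+1},\qquad v_iw_iw_{i+2},\qquad w_iu_iu_{i+4}.
\]
The construction is invariant under translation of the indices. The links change as follows.
\[
\begin{array}{c|c|c}
 \text{vertex}&\text{edges removed}&\text{edges added}\\ \hline
 u_0& v_0w_0,\ v_1w_3& v_0v_1,\ w_0u_4,\ w_3u_3\\
 v_0& w_0u_0,\ w_2u_6& w_0w_2,\ u_0v_1,\ u_6v_6\\
 w_0& u_0v_0,\ u_4v_5& u_0u_4,\ v_0w_2,\ v_5w_5
\end{array}
\]
Removing two edges of the same colour from a link leaves two paths of odd length. Each of them has its ends in different parts of $K_{7,7,7}$. Thus the first added edge joins the two paths, and the other two extend the resulting path. Every link is now a single path, so we have a surface. Its boundary is formed by the edges $u_iu_{i+4}$, $v_iv_{i+1}$ and $w_iw_{i+2}$.

The Euler characteristic is $21-168+105=-42$. A connected orientable surface with three boundary cycles has odd Euler characteristic, so this surface is non-orientable.
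\end{proof}

We call a copy of this surface a {\em block}. A {\em joint} is a copy of the complex on $\Z_7$ with the seven triangles $\{i,i+1,i+3\}$. These are the lines of the Fano plane, so each pair of vertices lies in exactly one of them. The $21$ edges of a joint form three $7$-cycles $C_1,C_2,C_3$, where $C_s$ consists of the edges $\{i,i+s\}$.

\begin{lemma}\label{lem:assemble}
Let $H$ be a connected simple bipartite graph without $4$-cycles. Suppose that one class consists of $k\geq1$ nodes of degree three, and the other of $k+j$ nodes of degree at most three. Then $H$ gives rise to a frozen non-orientable triangulation with $7k+10j$ vertices and Euler genus $49k+4j+2$.
\end{lemma}

\begin{proof}
Take a block for each node of the first class and a joint for each node of the second. For every arc of $H$, identify a boundary cycle of the block with one of the cycles $C_s$ of the joint, using no cycle twice. Cap each of the $3j$ unused cycles of the joints by a cone with a new apex. Since $H$ has no $4$-cycle, two blocks share at most one joint, and the result is a simplicial complex.

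Consider the vertex $0$ of a joint. Inside the joint, its link consists of the edges $\{1,3\}$, $\{-3,-2\}$ and $\{2,-1\}$. The block or cone on $C_s$ adds a path from $s$ to $-s$, and these three paths are disjoint. So the link is the single cycle
\[
 1,\ 3,\ \dots,\ -3,\ -2,\ \dots,\ 2,\ -1,\ \dots,\ 1 .
\]
The same argument applies to all vertices of the joints, and the link of an apex is a $7$-cycle. Hence we have a closed connected surface. It is non-orientable because it contains a block.

The vertex set of every block and of every cone is now a clique. Two triangles with a common edge either lie in the same block or cone, or one lies in a joint and the other in a block or cone attached to it. In both cases their four vertices are pairwise adjacent. So the triangulation is frozen.

There are $7(k+j)+3j$ vertices and $21(k+j)+147k+21j$ edges. The Euler characteristic is the number of vertices minus a third of the number of edges, which is $-49k-4j$.
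\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frozen}]
Write $g-2=49k+4j$ with $0\leq j\leq48$, and put $n=7k+10j\geq(g-2)/7$. Take a connected cubic bipartite graph of girth at least six with $k$ nodes in each class. Choose $j$ of the $k+1$ arcs outside a spanning tree. Detach each of them from its end in the second class, and give it a new node as its end. Lemma~\ref{lem:assemble} turns the resulting graph $H$ into a frozen triangulation with $n$ vertices and Euler genus $g$.

The configuration model for cubic bipartite graphs has $(3k)!$ pairings. A proportion bounded away from zero gives connected graphs of girth at least six, see \cite{Wormald}. Each isomorphism class arises from at most $2\cdot6^{2k}(k!)^2$ pairings. So there are $2^{\Omega(k\log k)}$ choices of the cubic graph.

Our triangulations have bounded vertex degrees, and hence $O(k)$ cliques. Specifying which cliques are joints and which are blocks determines $H$. From $H$ the cubic graph is recovered in at most $k^{48}$ ways. Thus each triangulation arises from only $2^{O(k)}$ cubic graphs, and the result follows.
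\end{proof}

\begin{corollary}\label{cor:negami}
Let $N(g)$ be the least number such that, for every closed surface of Euler genus $g$ and every $n\geq N(g)$, the Pachner graph of its $n$-vertex triangulations is connected. Then $N(g)=\Theta(g)$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:frozen} gives $N(g)>(g-2)/7$ for large $g$. The bound $N(g)=O(g)$ is due to Negami \cite{Neg01}.
\end{proof}

\end{document}
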